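\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{bbthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand\RR{{\mathbb{R}}}
\newcommand\CC{{\mathbb{C}}}
\newcommand\LL{{\mathcal{L}}}
\newcommand\KK{{\mathcal{K}}}

\title{The real Zeuthen problem is not maximal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $N=d(d+3)/2$ generic real lines in the projective plane and the
nonsingular curves of degree $d$ tangent to all of them. We prove that
for large $d$ these curves are never all real, so that Zeuthen's problem
is not maximal in general. More precisely, for every such configuration
at least $(cd)^N$ of the curves are real and at least $(cd)^N$ are not,
where $c>0$ is an absolute constant. Their total number is at most
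$(2d-2)^N$. The proof constructs curves with a floor structure for an
arbitrary configuration, without passing to a tropical limit.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Put $N=d(d+3)/2$. The Zeuthen number $N_d(l)$ counts the nonsingular
complex plane curves of degree $d$ which are tangent to $l$ generic lines
and contain $N-l$ generic points. The classical values with lines only
are $N_3(9)=33616$ and $N_4(14)=23011191144$ (see \cite{Vak99}). For a
real configuration $\LL$ of constraints, let $N_d^\RR(l,\LL)$ be the
number of real solutions. Fulton \cite[\S7.2]{Ful84} asked how many
solutions of an enumerative problem can be real, and a problem is called
maximal if all of them can.

Ronga \cite{Ron00} proved that Zeuthen's problem is maximal for $l=1$,
and Bertrand \cite{Ber08} proved it for $l=2$. Maximality also holds for
the $3264$ conics tangent to five conics \cite{RTV97}, and for conics
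meeting linear subspaces in any dimension \cite{BP13}. For concurrent
lines the question becomes a Hurwitz problem, where non-real solutions
can be forced \cite{AMN22}, but this says nothing about lines far from a
pencil. We show that the theorems of Ronga and Bertrand do not extend to
all $l$.

\begin{bbthm}\label{main}
There are $c>0$ and $d_0$ such that for every $d\ge d_0$ and every
generic configuration $\LL$ of $N=d(d+3)/2$ real lines,
\[
(cd)^N\ \le\ N_d^\RR(N,\LL)\ \le\ N_d(N)-(cd)^N .
\]
In particular the Zeuthen problem for $N$ lines is not maximal.
\end{bbthm}

B\'ezout's theorem gives $N_d(N)\le(2d-2)^N$. Hence the number of real
solutions and the number of non-real ones both have logarithm
$\frac12d^2\log d+O(d^2)$, uniformly in $\LL$. The lower bound is an
analogue of the logarithmic equivalence of Itenberg, Kharlamov and
Shustin \cite{IKS04} for rational curves through points. Their bound,
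like the bounds with tangency conditions in \cite{Wel06}, comes from an
invariant signed count. We use no such count. We do not compute $d_0$,
and we do not treat configurations containing points.

Here is the idea. Choose a line $M=\{y=0\}$ and write the equation of a
curve as $\sum_m b_m(x)y^{d-m}$, where $b_m$ is a binary form of degree
$m$. Suppose that the logarithms of the sizes of the $b_m$ form a very
concave sequence. Then tangency to a line meeting $M$ at $t$ can be
obtained by solving a small perturbation of
\[
b_m(t)^2=4\,b_{m-1}(t)\,b_{m+1}(t)
\]
for one value of $m$. We distribute the lines into rows $T_m$, one for
each such equation. If each row is concentrated far from the two
neighboring rows, the equations themselves force the concavity, and
Brouwer's theorem gives an exact solution. If $b_3b_5$ takes both signs
on $T_4$, the solution is not real.

The shape of these curves is borrowed from the floor decompositions of
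Brugall\'e and Mikhalkin \cite{BM09}, which were applied to tangency
conditions in \cite{BBM14}. There the configuration is chosen to be
stretched, whereas ours is given. To distribute its lines we use Ramsey's
theorem, in the spirit of \cite{BuM14}, and the absorption idea of
extremal combinatorics \cite{RRS06}.

\section{Tangency and rows of lines}

We fix a sufficiently small absolute constant $\delta>0$, put
$\theta=\delta^{1/2}$ and $\gamma=\delta^2/2$, and then take $d$ large.
The letter $C$ and the symbol $O(\cdot)$ stand for absolute constants,
\emph{independent of $\delta$}. The letter $c$ stands for positive
constants which may depend on $\delta$. All of them may change from one
occurrence to the next, and none depends on $d$ or $\LL$.

\subsection{Tangency}

Say that a curve $F=0$ \emph{touches} a line $L$ if $F|_L$ is zero or has
a multiple root. The lines touched by a reduced curve form a set of
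dimension at most one, and a nonsingular curve has finitely many
bitangents. A dimension count therefore shows that a generic $\LL$ has
the following properties.
\begin{itemize}
\item[(G1)] A reduced curve of degree $d'\le d$ touches at most
$d'(d'+3)/2$ lines of $\LL$.
\item[(G2)] A reduced curve $F=0$ of degree $d$ touching all $L\in\LL$ is
nonsingular, and each $F|_L$ has exactly one multiple root.
\item[(G3)] No three lines of $\LL$ are concurrent, and the intersection
points of three disjoint pairs of lines of $\LL$ are never collinear.
\end{itemize}
Most tangencies will be produced by the following lemma.

\begin{lemma}\label{neck}
Let $\omega^2=\alpha\alpha'\ne0$ and $\rho=|\omega/\alpha|$. Let $E$ be
holomorphic on the annulus $\rho/4\le|Y|\le4\rho$, with
$|E|=O(\theta)|\omega|$. Then
\[
\psi(Y)=\alpha Y+\beta+\alpha'/Y+E(Y)
\]
has exactly one critical point in the disc $|Y+\omega/\alpha|<\rho/4$,
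and it is simple. The critical value is $\beta-2\omega(1+\varepsilon)$
with $\varepsilon=O(\theta)$. If this value is zero, then $\psi$ has no
other zero in the annulus, and $|\psi-\alpha'/Y|<|\alpha'/Y|$ on the inner
circle.
\end{lemma}

\begin{proof}
With $Y=\omega Z/\alpha$ we have $\psi=\beta+\omega(Z+1/Z+O(\theta))$.
Apply Rouch\'e's theorem to the derivative on $|Z+1|=1/4$, and to $\psi$
on $|Z|=1/4$ and $|Z|=4$.
\end{proof}

\subsection{Choice of an axis}

Let $M$ be a real line with real homogeneous coordinates $x=(x_0,x_1)$,
and let $O\notin M$ be a real point. Extend the coordinates to
$(x_0:x_1:y)$, so that $M=\{y=0\}$ and $O=(0:0:1)$. The \emph{trace} of a
line $L\ne M$ is the point $L\cap M$. If $L$ has equation $\ell(x)=sy$,
its \emph{offset} is $|s|/\|\ell\|$, where the norm is Euclidean.
Rescaling $y$ multiplies all offsets by the same factor.

\begin{prop}\label{axis}
There are a real line $M$, a real coordinate $z=x_1/x_0$ on it, and
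numbers $0<A\le\gamma$ and $B\ge1/\gamma$ with the following properties.
\begin{enumerate}
\item Two lines of $\LL$ have trace $0$ and two have trace $\infty$. We
call them the base lines. The other lines have distinct traces, with
which we identify them.
\item Each of the following sets of non-base lines has at least $cN$
elements:
\[
G_-=\{|z|\le A\},\quad G_0=\{e^{-\gamma}\le z\le e^{\gamma}\},\quad
G_+=\{|z|\ge B\}.
\]
\item At least two traces lie in $[-\gamma B,-A/\gamma]$.
\item For any choice of $O$, the offset of a base line is at most $CB/A$
times the largest offset of a non-base line.
\end{enumerate}
\end{prop}

\begin{proof}
Regard the lines as points of the dual plane, and write $[i,j,k]$ for the
determinant of three of them. Let $K$ be large in terms of $\gamma$.

\emph{Step 1.} We claim that there is $n_0=n_0(K)$ such that any $n_0$
of the points include twelve which, in suitable coordinates, are
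$(1,u_i,v_i)$ with
\begin{equation}\label{rapid}
u_i,v_i>0,\qquad u_{i+1}\ge Ku_i,\qquad v_{i+1}/u_{i+1}\ge Kv_i/u_i .
\end{equation}
By the Erd\H os--Szekeres theorem \cite{ES35}, sufficiently many points
in general position include the vertices of a convex polygon with any
prescribed number of sides. Number these vertices in order, with
$[i,j,k]>0$ for $i<j<k$, and consider the cross-ratios
\[
\chi_m(i,j,k,l)=\frac{[m,i,j]\,[m,k,l]}{[m,i,k]\,[m,j,l]} .
\]
Color the increasing $5$-tuples $(i,j,k,l,m)$ according to which of the
inequalities $\chi_m(i,j,k,l)\le1/K$ and $\chi_i(j,k,l,m)\le1/K$ hold.

In a long increasing sequence of real numbers, the smallest gap has more
than $K$ gaps on one of its sides. So some four terms satisfy
\[
(t_j-t_i)(t_l-t_k)\le(t_k-t_i)(t_l-t_j)/K .
\]
Projecting from the first or the last vertex, we see that each of the
two inequalities holds somewhere in any large set of vertices. By
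Ramsey's theorem both hold for all $5$-tuples among some sixteen
vertices. Number these $-1,0,\dots,14$, and for $1\le i\le12$ put
\[
u_i=\frac{[-1,i,14]}{[i,13,14]},\qquad v_i=\frac{[-1,0,i]}{[i,13,14]} .
\]
For $i<j$ we have $u_i/u_j=\chi_{14}(-1,i,j,13)$ and
$v_iu_j/(u_iv_j)=\chi_{-1}(0,i,j,14)$. This proves the claim.

\emph{Step 2.} Given lines $L_1,\dots,L_{12}$ of $\LL$, let $M$ join
$L_3\cap L_9$ to $L_6\cap L_{12}$. Choose the coordinate in which the
trace of $L_i$ is
\[
z_i=\frac{[6,12,i]}{[3,9,i]}\cdot\frac{[3,9,7]}{[6,12,7]},
\]
and put $A=|z_{10}|$, $B=|z_2|/2$. Call the $12$-tuple \emph{good} if the
dual points form, in this order, a convex polygon in some affine chart,
and if
\begin{gather*}
A\le\gamma,\quad B\ge1/\gamma,\quad z_4,z_5\in[-\gamma B,-A/\gamma],\\
L_1\in G_+,\quad L_8\in G_0,\quad L_{11}\in G_- .
\end{gather*}
Under \eqref{rapid} we have $[i,j,k]=u_jv_k(1+O(1/K))$ for $i<j<k$.
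Hence, up to factors $1+O(1/K)$, the trace $z_i$ equals
\[
\frac{u_6}{u_3}\ \ (i=1,2),\quad -\frac{u_6}{u_i}\ \ (i=4,5),\quad
1\ \ (i=7,8),\quad -\frac{v_9/u_9}{v_i/u_i}\ \ (i=10,11).
\]
Such a tuple is good. Thus every $n_0$ lines of $\LL$ contain a good
tuple, and double counting gives at least $cN^{12}$ good tuples. At least
$cN^3$ of them share the nine entries other than $L_1,L_8,L_{11}$. These
nine entries determine $M,z,A,B$. So (2) and (3) hold, and (1) follows
from (G3).

\emph{Step 3.} Take equations $\ell_i$ of the lines of one of these
tuples, in an affine plane where they form a convex polygon. The
diagonals $\ell_3\ell_9$ and $\ell_6\ell_{12}$ cross at an equation of
$M$, which we may take to be $y$. Write $\ell_i=\pi_i(x)+s_iy$. The
$\pi_i$ form a convex polygon around $0$. The four base vertices lie on
the four half-axes, and $\pi_2,\pi_4,\pi_7,\pi_{10}$ lie in the four open
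quadrants, with slopes of modulus between $A/2B$ and $2B/A$.

Let $\pi_i$ be a base vertex, and let $\pi_j,\pi_k$ be those of the four
latter vertices which lie in the adjacent quadrants. Then
$\pi_i=\alpha\pi_j+\beta\pi_k$ with $\alpha,\beta>0$ and
$\alpha\|\pi_j\|+\beta\|\pi_k\|\le C(B/A)\|\pi_i\|$. Convexity gives
$\alpha+\beta\ge1$, so
\[
s_i=\alpha s_j+\beta s_k-(\alpha+\beta-1)\le\alpha s_j+\beta s_k .
\]
This is the required upper bound for $s_i/\|\pi_i\|$. If $\ell_{i'}$ is
the opposite base vertex, then $y$ is a convex combination of $\ell_i$
and $\ell_{i'}$. Hence $s_i/\|\pi_i\|>-s_{i'}/\|\pi_{i'}\|$, which gives
the lower bound.
\end{proof}

Fix two lines $L',L''\in G_0$ and take $O=L'\cap L''$. Let $L^*$ be a
non-base line of largest offset. The proposition is symmetric under
$z\mapsto1/z$, so we may assume that the trace of $L^*$ has $|z|\le1$.

\subsection{Rows}

A \emph{chart} is a basis $o=(p,q)$ of real linear forms in $x$, of
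determinant $\pm1$. It gives affine coordinates $X=q/p$ and $Y=y/p$, and
it is determined up to sign by $X$. Its \emph{arc} and its \emph{core}
are the sets of real points of $M$ where $|X|<1$ and $|X|\le\delta$
respectively. The opposite chart is $\bar o=(q,p)$. Define three charts
by
\[
o_-:\ X=\frac{\delta z}{A},\qquad
o_0:\ X=\frac{2(z-1)}{\delta(z+1)},\qquad
o_+:\ X=\frac{\delta B}{z}.
\]
Their arcs are disjoint, and their cores contain $G_-$, $G_0$, $G_+$
respectively. The cores of $\bar o_-$ and $\bar o_+$ cover $\RR M$, and
both contain $G_0$ and $[-\gamma B,-A/\gamma]$. The core of $\bar o_0$
contains $G_\pm$ and the traces of the base lines, which lie at
$X=\pm\delta/2$.

\begin{definition}
A system of rows is a partition $\LL=T_1\sqcup\dots\sqcup T_{d-1}$,
together with charts $o_1,\dots,o_{d-1}$, such that:
\begin{itemize}
\item $T_1=\{L',L'',L^*\}$, the row $T_m$ has $m+1$ lines for
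$2\le m\le d-2$, and $T_{d-1}$ has $2d$ lines, including the base lines;
\item the traces of $T_m$ lie in the core of $o_m$;
\item the arcs of $o_m$ and $o_{m+1}$ are disjoint for $m\ne3$;
\item $(o_1,\dots,o_6)=(\bar o_+,o_+,o_-,\bar o_+,o_+,o_-)$ and
$(o_{d-2},o_{d-1})=(o_0,\bar o_0)$;
\item $T_4$ consists either of five lines of $G_0$ (real type), or of
four lines of $G_0$ and one line with trace in $[-\gamma B,-A/\gamma]$
(imaginary type).
\end{itemize}
\end{definition}

The sizes of the rows add up to $N$. We regard $\bar o_-$ as a second
chart of the fourth row. Its core contains $T_4$, and its arc is disjoint
from that of $o_3$.

\begin{prop}\label{rows}
There is a system of rows of each type which uses at most $1/c$ distinct
charts.
\end{prop}

\begin{proof}
Call two charts a \emph{pair} if their arcs lie in $\{|\zeta|<1/4\}$ and
$\{|\zeta|>4\}$ for some real projective coordinate $\zeta$. For example,
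$(o_-,o_+)$ is a pair. We need two facts.

(a) \emph{For any large set of non-base lines there is a pair each of
whose cores contains a proportion at least $c$ of them.} Let
$J=\lceil16/\delta^2\rceil$, and divide the traces into $2J+3$ consecutive
blocks of nearly equal size. Let $z_0$ belong to a block of smallest
diameter $D$. The first or the last block is at distance at least $JD$
from $z_0$. Take $\zeta=\delta(z-z_0)/4D$ and the charts $X=4\zeta$,
$X=4/\zeta$.

(b) \emph{Given two pairs, some arc of the first is disjoint from some
arc of the second.} Otherwise choose points $w_{ij}$ in the four
intersections. The cross-ratio
\[
\frac{(w_{11}-w_{12})(w_{21}-w_{22})}{(w_{11}-w_{21})(w_{12}-w_{22})}
\]
has modulus less than $1$ when computed in the first coordinate, and
greater than $1$ when computed in the second. This is absurd.

By (b), if consecutive rows alternate between the charts of one pair, we
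can pass to any other pair after at most one more row.

Fill the rows $1,\dots,6,d-2,d-1$ as prescribed, taking the unspecified
lines from $G_-,G_0,G_+$. One of the two lines of
Proposition~\ref{axis}(3) differs from $L^*$, so both types are possible.
Let $k=\lfloor c'd\rfloor$ with $c'>0$ a small constant. For $6<m\le2k$
take $o_m=o_-$ if $m$ is even and $o_m=\bar o_-$ if $m$ is odd. For
$2k<m\le4k+1$ take $o_m=o_+$ if $m$ is odd and $o_m=\bar o_+$ if $m$ is
even. Among these rows, fill those with chart $o_\pm$ from $G_\pm$. Leave
those with chart $\bar o_\pm$ empty for now. They have $n_\pm$ places in
all, where $k^2/2\le n_-\le n_+\le4k^2$. Set aside $n_+$ further lines of
$G_0$ and $10d$ further lines of each of $G_\pm$. All this is possible if
$c'$ is small enough.

Next we fill the rows $4k+2,\dots,d-3$ in order. At every stage at least
$n_--20d\ge cN$ lines are neither placed nor set aside. Apply (a) to
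them, and pass to the resulting pair by (b). Fill rows alternately from
its two cores until one of them has fewer than $2d$ available lines. Keep
$d$ lines of each core for the next passage, apply (a) to the other
available lines, and repeat. Once the row $d-8$ is filled, pass back to
$(o_-,o_+)$ and alternate up to the row $d-3$. The lines of $G_\pm$ set
aside suffice for this and for the first passage. Each pair given by (a),
except perhaps the last, consumes at least $cN$ lines. So there are at
most $1/c$ of them.

There remain the $n_+$ lines of $G_0$ set aside, and exactly $n_-$ other
lines. Each of the latter lies in the core of $\bar o_-$ or of
$\bar o_+$, and we put it in an empty place with that chart. There is
room because $n_-\le n_+$. The lines of $G_0$ lie in both cores and fill
the remaining places.
\end{proof}

\section{Non-maximality}

Fix a system of rows. In a chart where its trace $t$ is finite, a line
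has an equation $X=t+sY$, and binary forms become polynomials in $X$.
Unless stated otherwise, the lines of $T_m$ are written in the chart
$o_m$. The lines $L',L''$ have $s=0$; call their traces $t',t''$. We
rescale $y$ by a real factor so that all three lines of $T_1$ satisfy
\begin{equation}\label{scale}
s=(t-t')(t-t'')/4 .
\end{equation}

For a form $b$ of degree $m$, let $\|b\|_o$ be the maximum of $|b|$ on
the sphere $|p|^2+|q|^2=1$ of $\CC^2$. Let $e(o,o')$ be the operator norm
of the transition matrix between two charts. This function is symmetric
and submultiplicative, $e(o,\bar o)=1$, and
$\|b\|_{o'}\le e(o,o')^m\|b\|_o$.

\subsection{A family of curves}

Put $n=d-1$. Let $t_1,\dots,t_{2n}$ be the distinct traces of $T_{d-1}$,
where $t_1,t_2=\pm\delta/2$ are those of the base lines. Let $\KK$ be the
compact convex set of the following complex parameters:
\begin{itemize}
\item $a_0,a_1,a_2$, with $|a_i|\le\theta$;
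\item $\varepsilon_t$ for $t\in T_m$ and $2\le m\le d-2$, with
$|\varepsilon_t|\le1/100$;
\item $\nu_t$ for $t\in T_m$, $2\le m\le d-2$ and $m\ne4$, subject to
\begin{equation}\label{sector}
\sum_{t\in T_m}\nu_t=1,\qquad
\nu_t\in\{0\}\cup\{|\arg|\le\pi/8\};
\end{equation}
\item $\tau_1,\dots,\tau_{2n}$, $\eta_1,\eta_2$ and a polynomial $R$ of
degree less than $2n$, such that the $\tau_i-t_i$, the $\eta_i$ and the
coefficients of $R$ have modulus at most $10^{-6n}$.
\end{itemize}
To each point of $\KK$ we attach a form
\[
F=\sum_{m=0}^d b_m(x)\,y^{d-m},\qquad b_0=a_0,\quad
b_m=\lambda_mf_m\ \ (m\ge1).
\]
We first define the forms $f_m$, and then the scalars $\lambda_m$.

In the chart $o_1$ put $f_1=a_1+(1+a_2)X$. For $2\le m\le d-2$ put, in
the chart $o_m$,
\begin{equation}\label{shape}
f_m=P_m(X)\sum_{t\in T_m}\frac{\iota_t\nu_t}{X-t},\qquad
P_m=\prod_{t\in T_m}(X-t).
\end{equation}
Here $\iota_t=\sqrt{-1}$ for the negative trace of $T_4$ in the imaginary
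type, and $\iota_t=1$ in all other cases. The $\nu_t$ of the fourth row
will be specified below, and will satisfy \eqref{sector}.

For the last two forms we work in the chart $o_{d-1}$. There $U=f_{d-2}$
equals $\prod(1-tX)\sum\nu_t/(1-tX)$, where $t$ runs over the traces of
$T_{d-2}$ in $o_{d-2}$. So $1.1^{-n}\le|U|\le1.1^n$ for $|X|\le2$, and
$|U|\le1.1^n|X|^{n-1}$ for $|X|\ge1$. Let $Q=\prod(X-\tau_i)$. On
$|X|\ge1/100$ we have $R/Q=o(1)$ as $d\to\infty$. Thus $Q+R$ has there a
holomorphic square root $Z$ with $1.1^{-n}\le|Z/X^n|\le1.1^n$, and
$\arg(Z/X^n)=o(1)$ for real $X$.

Split the Laurent series of $Z/U$ on $1/100\le|X|\le2$ as
$\Phi_++\Phi_-$, where $\Phi_-$ collects the negative powers. Cauchy's
formula on $|X|=1/100$ gives $\Phi_+=O(50^{-n})$ on $|X|\le\delta$ and
$\Phi_-=O(50^{-n})$ on $|X|\ge1/2$. Let $g$ be the affine function with
$g(t_i)=\Phi_+(t_i)-\eta_i$ for $i=1,2$. Its coefficients are
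$O(50^{-n}/\delta)$. Define
\begin{equation}\label{last}
\begin{aligned}
f_{d-1}&=U(\Phi_+-g)=Z-U(\Phi_-+g),\\
f_d&=\frac{f_{d-1}^2-Q-R}{4U}=-\tfrac14(\Phi_-+g)(f_{d-1}+Z).
\end{aligned}
\end{equation}
In each line the first expression is holomorphic for $|X|<2$ and the
second for $|X|>1/100$. By their growth at infinity, $f_{d-1}$ and $f_d$
are polynomials of degrees at most $d-1$ and $d$. Their norms are at most
$C^d$. Moreover $f_{d-1}=Z(1+o(1))$ on $|X|\ge1/2$, and
$f_{d-1}(t_i)=\eta_iU(t_i)$ for $i=1,2$.

\begin{lemma}\label{outside}
Let $1\le m\le d-1$, and let $o$ be a chart of the $m$-th row.
\begin{enumerate}
\item In the chart $o$, for real $|X|\ge1/2$ (including $\infty$), we
have $|f_m/X^m|\ge C^{-m}\|f_m\|_o$, and $\arg(f_m/X^m)$ is constant up
to $O(\theta)$.
\item Let the arc of $o'$ be disjoint from that of $o$. In the chart
$o'$, on $[-1/2,1/2]$, we have $|f_m|\ge C^{-m}e(o,o')^m\|f_m\|_o$, and
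$\arg f_m$ is constant up to $O(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear for $m=1$, and was just shown for $m=d-1$. Otherwise
$f_m=\prod(X-t)\sum w_t/(X-t)$ in the chart $o$, with $|t|\le\delta$. The
$w_t$ lie in a sector of angle $3\pi/4$. For the second chart of the
fourth row this holds because they are proportional to the numbers
$\iota_t\nu_t/t$ of \eqref{shape}. Consequently
\begin{equation}\label{nocancel}
\sum|w_t|\le C\Bigl|\sum w_t\Bigr|\le C\|f_m\|_o\le C^m\sum|w_t| .
\end{equation}
So $f_m/X^m=\prod(1-t/X)\,(\sum w_t)\,(1+O(\delta))$, where the product
is positive and at least $C^{-m}$.

(2) Write $q=\alpha p'+\beta q'$. On the closed arc of $o'$ we have
$|p|\le|q|$, so $q$ does not vanish there. Hence $|\beta|<|\alpha|$ and
$e(o,o')\le C|\alpha|$. For $p'=1$ and real $|q'|\le1/2$, the form $q$ has
constant sign and modulus at least $|\alpha|/2$. Now apply (1).
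\end{proof}

Let $2\le m\le d-2$. By the lemma, the numbers
$f_{m-1}(t)f_{m+1}(t)/(\iota_tP_m'(t))^2$, $t\in T_m$, are nonzero and
have the same argument up to $O(\theta)$. For $m=4$ this uses part (1)
for $f_3$: the argument of $f_3(t)/t^3$ is nearly constant, and
$\iota_t^2$ is the sign of $t$. We can therefore write, in a unique way,
\begin{equation}\label{rt}
\frac{f_{m-1}(t)f_{m+1}(t)}{(\iota_tP_m'(t))^2}=\Lambda_mr_t^2,\qquad
\sum_{t\in T_m}r_t(1+\varepsilon_t)=1,
\end{equation}
where the arguments of the $r_t$ differ by $O(\theta)$. The numbers
\[
\nu_t'=r_t(1+\varepsilon_t)
\]
satisfy \eqref{sector}, and $0<|r_t|\le2$. For $m=4$ they do not involve
$f_4$, and we complete the definition of $f_4$ by setting $\nu_t=\nu'_t$.
Finally put
\[
\lambda_1=\lambda_2=1,\qquad
\lambda_{m+1}=\frac{\lambda_m^2}{4\Lambda_m\lambda_{m-1}}\ \ (2\le m\le d-2),
\qquad \lambda_d=\frac{\lambda_{d-1}^2}{\lambda_{d-2}} .
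\]
This defines $F$ as a continuous function on $\KK$. The number
$\omega_t=\lambda_m\iota_tP_m'(t)r_t/2$ satisfies
\begin{equation}\label{omega}
\omega_t^2=b_{m-1}(t)b_{m+1}(t),\qquad
\nu_t=\nu_t'\iff b_m(t)=2\omega_t(1+\varepsilon_t).
\end{equation}
These relations hold in any chart, if $\omega_t$ is transformed as the
value of a form of degree $m$.

\subsection{Heights of the floors}

All estimates from now on are uniform on $\KK$. Put $o_d=o_{d-1}$ and,
for any chart $o$,
\[
\mu_0(o)=\theta,\qquad \mu_m(o)=\|b_m\|_{o_m}\,e(o,o_m)^m .
\]
For $m=4$ take the minimum of this expression over the two charts of the
row. Then
\begin{equation}\label{lip}
\|b_m\|_o\le\mu_m(o),\qquad \mu_m(o')\le e(o,o')^m\mu_m(o).
\end{equation}
Let $h_m=\mu_m/\mu_{m-1}$, the height of the $m$-th floor, and let
$\kappa_m=h_{m+1}/h_m=\mu_{m-1}\mu_{m+1}/\mu_m^2$.

The \emph{working chart} of a line $L\in T_m$ is $o_m$ if $m\ne4$, and
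the chart $X=z/|z(L)|$ if $m=4$. For $2\le m\le d-2$,
Lemma~\ref{outside} gives in the working chart
\begin{equation}\label{lower}
C^{-m}\mu_{m\pm1}\le|b_{m\pm1}(t)|\le C^m\mu_{m\pm1}.
\end{equation}
For $m\ne4$ this is part (2), and it holds for all $t\in[-1/2,1/2]$. For
$m=4$ it follows from part (1), since at the point $(1,\pm1)$ of the
working chart $o$ the form $q$ of $o_\pm$ has modulus $e(o,o_\pm)$.

\begin{lemma}\label{concave}
In every chart, $\kappa_m\le(C\theta)^m$ for $1\le m\le d-2$, and
$\kappa_{d-1}\kappa_{d-2}^{1/2}\le(C\theta)^d$. In particular
$h_1\ge h_2\ge\dots\ge h_{d-1}$ and $h_{d-2}\ge h_d$.
\end{lemma}

\begin{proof}
By \eqref{lip}, to bound $\kappa_m$ in every chart it suffices to bound
$\mu_{m-1}(o)\mu_{m+1}(o)/\|b_m\|_o^2$ for the charts $o$ of the $m$-th
row. This gives at once $\kappa_1\le C\theta$ and $\kappa_{d-1}\le C^d$.

Let $2\le m\le d-2$ and $m\ne4$. The polynomial $f_m$ is monic, so
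\[
\|b_m\|_{o_m}\ge|\lambda_m|=\frac{2|\omega_t|}{|P_m'(t)r_t|}
\ge\frac{|\omega_t|}{(2\delta)^m}.
\]
With \eqref{omega} and \eqref{lower} this gives
$\kappa_m\le(C\delta)^{2m}$, which also yields the bound for
$\kappa_{d-1}\kappa_{d-2}^{1/2}$.

Let $m=4$. Work in either chart of the row, and take the trace
$t\in T_4$ of largest modulus. By \eqref{nocancel},
$\|b_4\|\ge C^{-1}|b_4(t)|\,|t|^{-4}$. Since $\nu_t=\nu'_t$, relation
\eqref{omega} and Lemma~\ref{outside}(1) give
$|b_4(t)|^2\ge C^{-1}\mu_3\mu_5|t|^j$, with $j=3$ in the chart $\bar o_+$
and $j=5$ in the chart $\bar o_-$. Hence $\kappa_4\le C\delta^3$.
\end{proof}

The next lemma says that every line is almost vertical at the height
where it will be tangent.

\begin{lemma}\label{vertical}
Let $2\le m\le d-1$, and let $X=t+sY$ be a line of $T_m$ in its working
chart. Then $|s|h_m\le(C\theta)^{m-1}$ in that chart.
\end{lemma}

\begin{proof}
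Let $S(o)$ be the largest offset of a non-base line, measured with the
norm $\|\cdot\|_o$. Then $S(o')\le e(o,o')S(o)$, and a non-base line has
$|s|\le2S(o)$ in its working chart $o$. Put $H_m=S(o_m)h_m(o_m)$.

By \eqref{scale}, $L^*$ has $|s|\le C(\delta B)^{-2}$ in the chart $o_1$,
hence $|s|\le C(\delta B)^{-3/2}$ in the chart $x=(x_0,x_1)$. By the
choice of $L^*$, this bounds $S(x)$. As $e(x,o_+)=(\delta B)^{1/2}$, we
get $S(o_+)\le C/(\delta B)\le C\delta$. Thus $H_2\le C\delta$.

Suppose that $m,m+1\ne4$, and let $e=e(o_m,o_{m+1})$. The definitions
give $h_{m+1}(o_{m+1})=e^{-2m-1}h_{m+1}(o_m)$, so
\begin{equation}\label{step}
H_{m+1}\le e^{-2m}\kappa_m(o_m)H_m .
\end{equation}
This settles $m=3$. If $o$ is a working chart of the fourth row, then
$e(o_-,o)e(o,o_+)=e(o_-,o_+)$. Hence $h_3(o)=e(o,o_+)^{-5}h_3(o_+)$, and
$S(o)h_4(o)\le\kappa_3(o)\kappa_2(o_+)H_2$. This settles $m=4$. Since
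$o_5=o_2$, we have $H_5\le\kappa_4(o_+)H_2$, which settles $m=5$.

From here on we include the base lines in the definition of $S$. By
Proposition~\ref{axis}(4), this multiplies $H_5$ by at most
$C(B/A)e(x,o_+)^2\le C(B/A)^2$. In \eqref{step} for $m=5$ we gain the
factor $e^{-10}=(\delta^2B/A)^{-5}$. As $B/A\ge\delta^{-4}$, the gain
exceeds the loss. Induction on \eqref{step} now settles all $m\ge6$.
\end{proof}

\subsection{The tangency equations}

We define a continuous map $\KK\to\KK$ whose fixed points give curves
touching all the lines. New values of the parameters are marked with a
prime. The $\nu'_t$ have already been defined.

\medskip\noindent\emph{The middle rows.}
Let $2\le m\le d-2$, and let $X=t+sY$ be a line of $T_m$ in its working
chart. Write
\[
Y^{m-d}F(t+sY,Y)=b_{m-1}(t)Y+b_m(t)+b_{m+1}(t)/Y+E(Y).
\]
We claim that Lemma~\ref{neck} applies with $\omega=\omega_t$.

Put $y_*=(h_mh_{m+1})^{1/2}$ and $\Omega=\mu_{m-1}y_*=\mu_{m+1}/y_*$. By
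\eqref{lower}, the ratio $|\omega_t|/\Omega$ lies between $C^{-m}$ and
$C^m$, and so does $|Y|/y_*$ on the annulus. By Lemma~\ref{vertical},
$|sY|\le1$ there.

For $|j-m|\le1$ we have $|b_j(t+sY)-b_j(t)|\le C^m\mu_j|sY|$. So these
three indices contribute at most $C^m|s|h_m\Omega$ to $|E|$. Any other
index $j$ contributes at most $C^{j+m|j-m|}\mu_jy_*^{m-j}$. By
Lemma~\ref{concave},
\begin{align*}
\frac{\mu_jy_*^{m-j}}{\Omega}&=\prod_{i=j+1}^{m-1}\frac{y_*}{h_i}
\le(C\theta)^{(m-1)(m-1-j)}&&(j\le m-2),\\
\frac{\mu_jy_*^{m-j}}{\Omega}&=\prod_{i=m+2}^{j}\frac{h_i}{y_*}
\le\prod_{i=m+2}^j(C\theta)^{i-1}&&(j\ge m+2).
\end{align*}
In both cases $j+m|j-m|$ is at most a constant multiple of the exponent
of $\theta$. Summing over $j$ and using Lemma~\ref{vertical}, we get
$|E|=O(\theta)|\omega_t|$, as claimed. For $m\ne4$ the same proof applies
with $t$ replaced by any number in $[-1/2,1/2]$.

Let $\varepsilon'_t=O(\theta)$ be the number $\varepsilon$ of
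Lemma~\ref{neck}. If $\varepsilon_t'=\varepsilon_t$ and $\nu'_t=\nu_t$,
the critical value vanishes by \eqref{omega}, and the curve touches the
line.

\medskip\noindent\emph{The first row.}
Set $y=1$ and use the coordinates $(p,q)$ of $o_1$. There $h_j\le C\delta$
for $j\ge3$, by Lemma~\ref{concave}. Hence for $|p|,|q|\le3$,
\[
F=a_0+a_1p+(1+a_2)q+p^2+O(\delta).
\]
For complex $|t|\le1$, restrict $F$ to the line $q=tp+s$, where
$s=t^2/4+O(\delta)$ is given by \eqref{scale}. The restriction has exactly
one critical point in $|p|<1$. The critical value is holomorphic in $t$,
and equals
\[
a_0+(1+a_2)s-\tfrac14\bigl(a_1+(1+a_2)t\bigr)^2+O(\delta)
=a_0-\tfrac12a_1t-\tfrac14a_2t^2+O(\delta).
\]
Let $V_0+V_1t+V_2t^2$ interpolate it at the three traces of $T_1$, and put
\[
a_0'=a_0-V_0,\qquad a_1'=a_1+2V_1,\qquad a_2'=a_2+4V_2 .
\]
Hermite's integral formula for the interpolating polynomial, taken on
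$|t|=1$, gives $a_i'=O(\delta)$. So $|a'_i|\le\theta$. If $a'_i=a_i$ for
all $i$, the curve touches the lines of $T_1$.

\medskip\noindent\emph{The last row.}
Work in the chart $o_{d-1}$. Call a quantity \emph{negligible} if its
modulus is at most $C^d\theta^{d-2}$. Since $\delta$ is small, negligible
quantities are smaller than $10^{-6n}$. Put $Y=hW$ with
$h=\lambda_{d-1}/\lambda_{d-2}$, so that $|h|\le C^dh_{d-1}$. By
Lemma~\ref{vertical}, the lines of $T_{d-1}$ become $X=t_i+\sigma W$ with
$\sigma$ negligible. For $|X|\le2$ and $|W|\le10^d$, the difference
\[
F/\lambda_d-(UW^2+f_{d-1}W+f_d)
\]
is bounded by $\sum_{j\ge1}(C^d\kappa_{d-2})^j$, and is thus negligible.

Let $|t|\le3/2$ and $|\sigma|\le C^{-d}$, with $C$ large enough. By
Rouch\'e's theorem, the restriction of $F/\lambda_d$ to $X=t+\sigma W$ has
exactly one critical point $W(t,\sigma)$ in $|W|<5^d$. This point and the
critical value $V(t,\sigma)$ are holomorphic in $(t,\sigma)$. By
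\eqref{last}, up to negligible terms,
\begin{equation}\label{crit}
W(t,0)=-\frac{f_{d-1}(t)}{2U(t)},\qquad
V(t,0)=-\frac{Q(t)+R(t)}{4U(t)} .
\end{equation}
Let $R'$ be the remainder of the holomorphic function $4UV(\cdot,0)+Q+R$
on division by $Q$. Its coefficients are negligible, again by Hermite's
formula. If $R'=R$, then $V(\tau_i,0)=0$ for all $i$.

Differentiating the critical value gives
$\partial_\sigma V=W\,\partial_tV$. So $V$ is constant along the solutions
of $dt/d\sigma=-W(t,\sigma)$. Following them to $\sigma=0$, we obtain for
$|t|\le1$ and $|\sigma|\le C^{-d}$ a holomorphic function $\Theta$ with
$|\Theta|\le3/2$ and
\[
V(t,\sigma)=V(\Theta(t,\sigma),0),\qquad \Theta(t,0)=t,\qquad
\partial_\sigma\Theta(t,0)=W(t,0).
\]
For each $i$ fix a line $X=t_i+\sigma_iW$ of $T_{d-1}$. For $i=1,2$ let
$X=t_i+\tilde\sigma_iW$ be the second base line with this trace. Put
\[
\tau_i'=\Theta(t_i,\sigma_i),\qquad
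\eta_i'=\eta_i+2\,
\frac{\Theta(t_i,\sigma_i)-\Theta(t_i,\tilde\sigma_i)}{\sigma_i-\tilde\sigma_i}.
\]
By Cauchy's estimates $\tau_i'-t_i$ is negligible, and the difference
quotient differs negligibly from $W(t_i,0)$. By \eqref{crit} the latter
differs negligibly from $-\eta_i/2$, so $\eta'_i$ is negligible too. If
$R'=R$, $\tau'_i=\tau_i$ and $\eta'_i=\eta_i$, then $V$ vanishes at all
$2d$ lines of $T_{d-1}$, and the curve touches them.

\subsection{Main theorem}

\begin{prop}\label{solution}
Every system of rows yields a nonsingular curve of degree $d$ tangent to
all lines of $\LL$. It can be chosen real for a system of real type, and
it is not real for a system of imaginary type.
\end{prop}

\begin{proof}
By Brouwer's theorem the map $\KK\to\KK$ has a fixed point. The
corresponding curve $F=0$ touches all the lines.

We check that it is reduced. Write $F=F_1F_2$, where $F_1$ is the product
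of the simple irreducible factors. Let $X=t+sY$ be a line of $T_m$ with
$m\ne1,4$, and suppose that the double root found on it lies on $F_2=0$.
Then all nearby lines carry a multiple root close to it. So the critical
value considered above vanishes for nearby values of $t$, and by
analyticity for all $t\in[-1/2,1/2]$. Take $t=1/2$. If $m\le d-2$, then
$|b_m(t)|\ge C^{-m}\mu_m$ by Lemma~\ref{outside}(1), whereas
$|b_{m-1}(t)b_{m+1}(t)|\le C^m\kappa_m\mu_m^2$. By Lemmas~\ref{neck} and
\ref{concave} the critical value is not zero. If $m=d-1$, then
$|V(1/2,0)|\ge C^{-d}$ by \eqref{crit}, and $V(1/2,\sigma)$ differs
negligibly from $V(1/2,0)$. In both cases we have a contradiction.

Thus $F_1=0$ touches at least $N-8$ lines. If $F_2$ were not constant we
would have $\deg F_1\le d-2$, and (G1) would allow only $N-2d-1$ lines.
So $F$ is reduced, and the curve is nonsingular by (G2).

For a system of real type, every step of the construction commutes with
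complex conjugation. The map therefore preserves the set of real points
of $\KK$, which is compact and convex. A fixed point in this set gives a
real form $F$.

For a system of imaginary type, let $t<0<u$ be two traces of $T_4$. Then
\[
\frac{b_4(t)}{b_4(u)}=\sqrt{-1}\;\frac{\nu_t}{\nu_u}\,\frac{P_4'(t)}{P_4'(u)} .
\]
This number is not real, because $|\arg(\nu_t/\nu_u)|\le\pi/4$. Hence $F$
is not proportional to a real form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take a system of either type from Proposition~\ref{rows}. The rows
$7,\dots,d-3$ contain $N'=N-O(d)$ lines. Group these lines according to
the chart of their row. This gives $J\le1/c$ groups, of sizes
$n_1,\dots,n_J$. Any permutation of the lines within each group gives a
system of the same type. The number of distinct systems obtained is
\[
\frac{n_1!\cdots n_J!}{\prod_{m=7}^{d-3}(m+1)!}\ \ge\
\frac{N'!}{J^{N'}d^{N'}}\ \ge\ (cd)^N .
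\]

The curves which Proposition~\ref{solution} attaches to these systems are
distinct. Indeed, let $L$ be one of the $N'$ lines. Its working chart is
the same in all the systems. By (G2), the polynomial $F(t+sY,Y)$ has a
single multiple root. If $L\in T_m$, then Lemma~\ref{neck} and Rouch\'e's
theorem show that exactly $d-m-1$ roots have smaller modulus than this
one. So the curve determines the row of each line.

The systems of real type thus give at least $(cd)^N$ real curves, and
those of imaginary type give at least $(cd)^N$ non-real ones.
\end{proof}

\begin{thebibliography}{AMN+22}

\bibitem[AMN+22]{AMN22}
Daniele Agostini, Hannah Markwig, Clemens Nollau, Victoria Schleis,
Javier Sendra-Arranz, and Bernd Sturmfels.
\newblock Recovery of plane curves from branch points.
\newblock arXiv:2205.11287.

\bibitem[BBM14]{BBM14}
Beno\^it Bertrand, Erwan Brugall\'e, and Grigory Mikhalkin.
\newblock Genus 0 characteristic numbers of the tropical projective plane.
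\newblock {\em Compos. Math.}, 150(1):46--104, 2014.

\bibitem[Ber08]{Ber08}
Beno\^it Bertrand.
\newblock Real Zeuthen numbers for two lines.
\newblock {\em Int. Math. Res. Not.}, 2008. arXiv:0710.1095.

\bibitem[BM09]{BM09}
Erwan Brugall\'e and Grigory Mikhalkin.
\newblock Floor decompositions of tropical curves: the planar case.
\newblock In {\em Proceedings of G\"okova Geometry-Topology Conference
2008}, pages 64--90, 2009.

\bibitem[BP13]{BP13}
Erwan Brugall\'e and Nicolas Puignau.
\newblock Enumeration of real conics and maximal configurations.
\newblock {\em J. Eur. Math. Soc.}, 15, 2013. arXiv:1102.1834.

\bibitem[BuM14]{BuM14}
Boris Bukh and Ji\v r\'i Matou\v sek.
\newblock Erd\H os--Szekeres-type statements: Ramsey function and
decidability in dimension 1.
\newblock {\em Duke Math. J.}, 163(12):2243--2270, 2014.

\bibitem[ES35]{ES35}
Paul Erd\H os and George Szekeres.
\newblock A combinatorial problem in geometry.
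\newblock {\em Compos. Math.}, 2:463--470, 1935.

\bibitem[Ful84]{Ful84}
William Fulton.
\newblock {\em Introduction to intersection theory in algebraic geometry}.
\newblock CBMS Regional Conference Series 54, Amer. Math. Soc., 1984.

\bibitem[IKS04]{IKS04}
Ilia Itenberg, Viatcheslav Kharlamov, and Eugenii Shustin.
\newblock Logarithmic equivalence of Welschinger and Gromov--Witten
invariants.
\newblock {\em Russian Math. Surveys}, 59(6):1093--1116, 2004.

\bibitem[Ron00]{Ron00}
Felice Ronga.
\newblock A real Riemann--Hurwitz theorem.
\newblock {\em Bol. Soc. Brasil. Mat. (N.S.)}, 31(2):175--187, 2000.

\bibitem[RRS06]{RRS06}
Vojt\v ech R\"odl, Andrzej Ruci\'nski, and Endre Szemer\'edi.
\newblock A Dirac-type theorem for 3-uniform hypergraphs.
\newblock {\em Combin. Probab. Comput.}, 15:229--251, 2006.

\bibitem[RTV97]{RTV97}
Felice Ronga, Alberto Tognoli, and Thierry Vust.
\newblock The number of conics tangent to five given conics: the real case.
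\newblock {\em Rev. Mat. Univ. Complut. Madrid}, 10(2):391--421, 1997.

\bibitem[Vak99]{Vak99}
Ravi Vakil.
\newblock The characteristic numbers of quartic plane curves.
\newblock {\em Canad. J. Math.}, 51(5):1089--1120, 1999.

\bibitem[Wel06]{Wel06}
Jean-Yves Welschinger.
\newblock Towards relative invariants of real symplectic four-manifolds.
\newblock {\em Geom. Funct. Anal.}, 16(5):1157--1182, 2006.

\end{thebibliography}
\end{document}
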